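# The ordinal maximin share gap is polylogarithmic

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been open since Budish's 2011 paper whether $n$ agents with additive valuations can always be given their 1-out-of-$(n+1)$ maximin shares. We show that they cannot. The 1-out-of-$(n+\delta)$ share can fail for $\delta=\Omega(\sqrt{\log n/\log\log n})$, even with only two distinct valuations. With the $n+O(\log^2 n)$ guarantee of Feige and Grinberg, this shows that the necessary relaxation is polylogarithmic. We prove both bounds for chores as well. The construction also raises the lower bound on the additive integrality gap of bin packing from $\Omega(\log^*\mathrm{OPT})$ to $\Omega(\sqrt{\log \mathrm{OPT}/\log\log \mathrm{OPT}})$.

## 1. Introduction

There are $n$ agents with nonnegative additive valuations $v_i$ on a finite set of indivisible goods. Agent $i$'s *1-out-of-$d$ maximin share* is
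$$\mathrm{MMS}_i^d=\max_{(J_1,\dots,J_d)}\ \min_j v_i(J_j),$$
where the maximum is over partitions of the goods into $d$ bundles. A *1-out-of-$d$ MMS allocation* gives every agent at least this value. For chores, agents have nonnegative additive costs and the share is the corresponding min–max. All chores must be allocated, and each agent's cost must be at most her share.

For $d=n$, such allocations need not exist [2, 3]. They exist when there are at most $n+5$ goods [3], and Hsu [4] extended this to chores and to most mixed instances. Results of this kind cannot go beyond $n+O(\log n)$ items [5], so a general guarantee requires relaxing the share. Budish [1] proposed $d=n+1$ and achieved it when a few extra goods may be added.

Let $\Delta^+(n)$ be the least $\delta\ge 0$ such that every $n$-agent goods instance has a 1-out-of-$(n+\delta)$ MMS allocation. Define $\Delta^-(n)$ for chores in the same way, with $d=n-\delta$.

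### Previous results

For goods, the guarantee was improved from $d=2n-2$ [6] to about $3n/2$ [7], then to $4\lceil n/3\rceil$ [8], and then to $n+O(\sqrt{n\log n})$ [9]. The best bound is due to Feige and Grinberg [10, 11]:
$$\Delta^+(n)=O(\log^2 n).$$
They also proved that a $1-o(1)$ fraction of $\mathrm{MMS}^n$ is always achievable [11]. For chores, the best guarantee I know of is $d=\lfloor 3n/4\rfloor$ [13].

On the negative side, only the failure of $d=n$ was known. The value $d=n+1$ is achievable for four agents [12], and the general question is stated as open in [7, 9].

### New results

**Theorem 1.** There is a constant $\varepsilon>0$ such that the following holds for all sufficiently large $n$, with $\delta=\lfloor\varepsilon\sqrt{\log n/\log\log n}\rfloor$.

1. There is an instance with $n$ agents and $3(n+\delta)$ goods in which every allocation leaves more than $\delta$ agents below their 1-out-of-$(n+\delta)$ maximin shares.
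2. There is an instance with $n$ agents and $3(n-\delta)$ chores that has no 1-out-of-$(n-\delta)$ MMS allocation.

Each instance has only two distinct additive valuation (or cost) functions.

Since $\mathrm{MMS}^d_i$ is nonincreasing in $d$, this rules out $d=n+1$ for goods, and also $d=n+C$ for every constant $C$.

**Theorem 2.** $\Delta^-(n)=O(\log^2 n)$.

Theorems 1 and 2 and [10] give, for both goods and chores,
$$\Omega\!\left(\sqrt{\log n/\log\log n}\right)\le\Delta^\pm(n)\le O(\log^2 n).$$

The last result concerns the configuration (Gilmore–Gomory) LP for bin packing. This LP minimizes the total weight of a fractional cover of the items by sets that fit in one bin. Its additive integrality gap was known to be $O(\log\mathrm{OPT})$ [15] and $\Omega(\log^*\mathrm{OPT})$ [14].

**Theorem 3.** For all sufficiently large $N$, there is a bin packing instance with $3N$ items of sizes in $(1/4,1/2)$ such that
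$$\mathrm{LP}\le N\qquad\text{and}\qquad \mathrm{OPT}\ge N+\Omega\!\left(\sqrt{\log N/\log\log N}\right).$$

### Method and credit

Known MMS counterexamples rely on exact ties. Those ties are fragile here, because a single spare item lets every other item be replaced by the next better one. We need an obstruction that survives an additive error in every prefix count of the items.

Section 2 builds such an obstruction on a tree. Each node can pay to cover only half of its children, so some root-to-leaf path stays uncovered. The main new device is a way to keep each node's budget local using a single linear inequality on triples of items. It makes the size $2^{O(K^2\log K)}$ for error $K$, instead of a tower. Section 3 converts the obstruction into a switch that forces more than two thirds of the bundles to go to agents of one type.

The uncovered-path argument goes back to Hoffman's example in discrepancy theory (see [18]). The two-colour version resembles Pálvölgyi's indecomposable coverings [19]. I recall the idea of encoding interval covers of competing trees in item sizes from a 2026 disproof of the modified integer round-up conjecture, which I attribute from memory to OpenAI. Using common large weights with small agent-specific corrections is standard [2, 3, 5]. Theorem 2 uses iterated rounding in the style of [16] and the picking-sequence reduction of [17]. The proofs rely on none of these works as a black box.

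## 2. A path that cannot be covered

### The path

Fix integers $h,k\ge1$ and put $q_g=(2k+2)^{g+1}$. Take an ordered rooted tree of height $h$ in which every node at depth $g<h$ has $2q_g$ children. Half of the children of each node get colour 1 and half get colour 2. The root has no colour.

For each node $v$, define a path $P_v$, drawn from left to right.

- If $v$ is a leaf, $P_v$ is a single *leaf edge*.
- Otherwise, $P_v$ starts with a *fuel edge*. Then, for each child $u$ of $v$ in order, it has a *gap edge* followed by $P_u$.

The edges introduced at $v$ are *owned* by $v$. The paths of distinct children of $v$ are vertex-disjoint. Let $P$ be the path of the root. Its number of edges is
$$E=2^{O(h^2\log(2k))}.$$

Number the nodes $\pi(v)=1,2,\dots$ in post-order, with children taken from left to right before their parent. Fix any integer $Z>2E$ and put $\sigma_v=Z^{\pi(v)}$.

Each edge has a *fuel* and a *length*. The fuel edge of $v$ has fuel $\sigma_v$ and length $0$. A gap or leaf edge owned by $v$ has length $2\sigma_v$ and fuel $0$. Two facts follow directly.

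**(S1)** Every edge in $P_v$ or to the left of $P_v$ is owned by $v$, by a proper ancestor of $v$, or by a node that precedes $v$ in post-order.

**(S2)** The edges owned by nodes preceding $v$ have total fuel less than $\sigma_v$ and total length less than $\sigma_v$.

### Trips

For a vertex $x$, let $F(x)$ and $L(x)$ be the total fuel and total length to the left of $x$.

A *trip* is a triple $(a,b,c)$ of vertices, not necessarily distinct or in left-to-right order. Its *first leg* goes from $a$ to $b$, and its *second leg* goes from $b$ to $c$. The trip is *feasible* if
$$L(c)-L(b)\le F(b)-F(a). \tag{1}$$
Thus the first leg collects fuel and the second leg spends it.

For an edge $xy$ with $x$ on the left, the trips $(x,y,y)$ and $(y,y,x)$ are feasible. So is every *idle* trip $(x,x,x)$.

A leg crosses an edge *forward* if it passes over the edge from left to right, and *backward* if it passes from right to left. Given a multiset of trips, let $f(e)$ be the number of first legs crossing $e$ forward minus the number crossing it backward. Define $s(e)$ in the same way for second legs.

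Let $\alpha(x),\beta(x),\gamma(x)$ count the trips whose first, middle and last vertex, respectively, is $x$. Then
$$f(e)=\sum_{x\text{ left of }e}(\alpha(x)-\beta(x)),\qquad s(e)=\sum_{x\text{ left of }e}(\beta(x)-\gamma(x)). \tag{2}$$
Since $\alpha,\beta,\gamma$ have equal totals, $f$ determines $\alpha-\beta$ and $s$ determines $\beta-\gamma$.

Define the *budget* of an edge by
$$p(e)=\sum_{v\text{ internal},\ e\in P_v}q_{\operatorname{depth}(v)}.$$

For a node $u$ with parent $v$, the *mark* of $u$ is the trip
$$(\text{left end of }P_v,\ \text{left end of }P_u,\ \text{right end of }P_u).$$
It is feasible, because it collects at least $\sigma_v$ and $P_u$ has length less than $\sigma_v$ by (S2).

Let $\mathcal M_t$ be the set of marks of all nodes of colour $t$. It satisfies $0\le f\le p$ and $0\le s\le h$. On a leaf edge, $s$ equals the number of nodes of colour $t$ on the corresponding root-to-leaf path.

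**Lemma 4.** Suppose a finite multiset of feasible trips has $f(e)\le p(e)+k$ on every fuel edge and $s(e)\ge-k$ on every gap edge. Then some leaf edge is crossed forward by no second leg.

*Proof.* Call a node *clear* if no gap or leaf edge that it owns is crossed forward by a second leg. The root is clear, since the total fuel on $P$ is less than $2\sigma_{\rm root}$.

Suppose $v_0,\dots,v_g=v$ is a path of clear nodes starting at the root, with $g<h$. It suffices to find a clear child of $v$. Let $e$ be the fuel edge of $v$, and put $S=q_0+\dots+q_{g-1}$.

*Few first legs cross $e$ backward.* Let $(a,b,c)$ be a trip whose first leg does so. Then $b$ is left of $e$, and $F(b)-F(a)\le-\sigma_v$. By (1), the second leg goes left from $b$ over a length of at least $\sigma_v$. By (S1) and (S2), it crosses backward a gap edge owned by a proper ancestor of $v$.

There are $2S$ such gap edges. No second leg crosses any of them forward, so at most $k$ second legs cross each one backward. Hence at most $2kS$ first legs cross $e$ backward.

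*Few first legs cross $e$ forward.* We have $p(e)=q_g+S$ and $(2k+1)S=q_g-(2k+2)$. So the number of first legs crossing $e$ forward is at most
$$p(e)+k+2kS=q_g+(2k+1)S+k<2q_g .$$
Therefore $v$ has a child $u=v_{g+1}$ such that none of these trips has its middle vertex in $P_u$.

*The child $u$ is clear.* Suppose the second leg of a trip $(a,b,c)$ crosses forward a gap or leaf edge owned by $u$. Then $L(c)-L(b)\ge2\sigma_u$, and $b$ lies in $P_u$ or to its left.

If $b\in P_u$, the choice of $u$ implies that $a$ is to the right of $e$. The first leg therefore crosses no fuel edge of a proper ancestor of $u$. By (S1) and (S2), $F(b)-F(a)<2\sigma_u$. This contradicts (1).

If $b$ is left of $P_u$, take the largest $j\le g$ with $b\in P_{v_j}$. Then $b$ is left of $P_{v_{j+1}}$. So the second leg crosses forward the gap edge immediately before $P_{v_{j+1}}$. That edge is owned by the clear node $v_j$, a contradiction. ∎

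## 3. A switch between two types

### Items

Fix an integer $K\ge1$. Use the path $P$ with parameters
$$D=20K,\qquad h=4D,\qquad k=K+2D.$$
Extend $P$ on the left by $R$ *short edges* of fuel $0$, where $R$ is chosen below. These edges and their endpoints form the *short section*, on which $F=0$. Take $Z>\max(2E,2R+1)$. Note that $E$ does not depend on $Z$ or $R$.

There are two *types* $t\in\{1,2\}$ and two *sides* $i\in\{1,2\}$. For type $t$ on side $i$, each short edge has length $1$ if $i=t$ and length $2$ otherwise. Let $L_{t,i}(x)$ be the resulting total length to the left of $x$.

Items are of three kinds, A, B and C, and each item sits at a vertex. An A-item has an integer *bonus*. A B-item or C-item has a side. Type $t$ gives the items the following integer *scores* $u_t$:

| Item at vertex $x$ | Score $u_t$ |
|---|---|
| A-item | $\text{bonus}-F(x)$ |
| B-item on side $i$ | $F(x)+L_{t,i}(x)$ |
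| C-item on side $i$ | $-L_{t,i}(x)$ |

A *triple* consists of an A-item, a B-item and a C-item, with the last two on the same side $i$. We view it as a trip $(a,b,c)$ with a side and a bonus. It is *$t$-feasible* if its total score is nonnegative, that is,
$$L_{t,i}(c)-L_{t,i}(b)\le F(b)-F(a)+\text{bonus}. \tag{3}$$
We write $s_i,\beta_i,\gamma_i$ for $s,\beta,\gamma$ restricted to side $i$. The second identity in (2) holds for each side separately.

**Proposition 5.** There is $N_0=2^{O(K^2\log(2K))}$ such that, for every $N\ge N_0$, one can choose $R$ and a set of $3N$ items with the following properties.

1. For each type $t$, the items can be partitioned into $N$ triples that are all $t$-feasible.
2. Take any family of at least $N-K$ disjoint triples, each labelled with a type for which it is feasible. Then more than $2N/3$ of them have the same label.

### Construction and proof of part 1

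Put $p(e)=0$ on the short edges. For each side $i$, define a *demand* $r_i$:

- $r_i(e)=D$ if $e$ is short;
- $r_i(e)=2D$ if $e$ is a leaf edge whose root-to-leaf path has at least $2D$ nodes of colour $i$;
- $r_i(e)=0$ otherwise.

For each type $t$ we build a multiset of $t$-feasible trips, called its *plan*. Put $t'=3-t$, and let $z,z'$ be the left and right ends of the extended path. Start with the following trips.

- The marks $\mathcal M_t$, on side $t$, with bonus $0$.
- $2D$ *long* trips $(z,z,z')$ on side $t'$. Their bonus is $2R$ plus the length of $P$.
- For each short edge $xy$, $D$ *plus* trips $(x,x,y)$ on side $t$, with bonus $1$.
- For each short edge $xy$, $D$ *minus* trips $(y,y,x)$ on side $t'$, with bonus $-2$.

All of these satisfy (3). On the short edges we have $f=0$, $s_t=D$ and $s_{t'}=2D-D=D$. On $P$ we have $f\le p$, $s_t\ge r_t$ and $s_{t'}=2D\ge r_{t'}$.

All further trips have bonus $0$. For each edge $xy$ of $P$, add copies of $(x,y,y)$ on side 1 until $f=p$. On each side $i$, add copies of $(y,y,x)$ until $s_i=r_i$. By (2), the two plans now agree in $\alpha-\beta_1-\beta_2$ and in each $\beta_i-\gamma_i$.

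Next add idle trips to raise each $\beta_i(x)$ to the larger of its values in the two plans. The plans then agree in $\alpha$, $\beta_i$ and $\gamma_i$. They also have the same A-items of nonzero bonus. Hence they are two partitions of the same collection of items.

It remains to fix the size. Each plan has $2DR$ plus and minus trips. Before the idle trips are added, it has $O(E^2)$ other trips, because $p(e),h,D\le E$. The plus and minus trips contribute equally to $\beta_i(x)$ in the two plans, except at the two ends of the short section, where the contributions differ by $D$. So only $O(E^2)$ idle trips are added.

Each plan therefore has at most $2DR+Q$ trips, for some integer $Q=O(E^2)$ independent of $R$. Put $N_0=Q+2D(Q+2D)$. Given $N\ge N_0$, choose $R=\lfloor (N-Q)/(2D)\rfloor$, and add identical idle trips to both plans until each has $N$ trips. Since $R\ge Q+2D$,
$$N-2DR\le R\qquad\text{and}\qquad K\le R. \tag{4}$$
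This proves part 1.

### Proof of part 2

Call a triple long, plus or minus according to the bonus of its A-item. The given family omits at most $K$ items of each kind. By (2), it satisfies
$$s_i(e)\ge r_i(e)-K\qquad\text{for every side $i$ and edge $e$.} \tag{5}$$

**Step 1: almost all long triples lie on one side.** Temporarily delete the long triples. At most $K+2D=k$ items of each kind are now omitted. By (2), $f\le p+k$ on the fuel edges and $s_1+s_2\ge-k$ on the gap edges.

Contract the short section to the left end of $P$, and forget sides and bonuses. By (3), each resulting trip violates (1) by at most $2R+1<Z$. Both sides of (1) are multiples of $Z$, so each trip is feasible.

By Lemma 4, there is a leaf edge $e$ such that, in the original family, only second legs of long triples cross $e$ forward. Its root-to-leaf path has $4D$ coloured nodes, so $r_i(e)=2D$ for some side $i$. Fix this $i$ and put $j=3-i$. By (5), at least $2D-K$ long triples lie on side $i$. Hence at most $K$ lie on side $j$.

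**Step 2: most plus triples have label $j$.** Suppose a second leg crosses a short edge forward. Then $F(b)=0$, so (3) forces the triple to be long or plus. If it is plus, (3) also shows that it crosses exactly one short edge and that its label equals its side.

Let $X_i,X_j$ count these plus triples on the two sides, so that $X_i+X_j\le DR$. Let $Y_i,Y_j$ count all backward crossings of short edges by second legs on the two sides. Sum (5) over the short edges, first for side $j$ and then for both sides:
$$KR+X_j-Y_j\ge(D-K)R,$$
$$2DR+X_i+X_j-Y_i-Y_j\ge2(D-K)R.$$
It follows that
$$X_j\ge(D-2K)R,\qquad Y_j\le2KR,\qquad Y_i+Y_j\le(D+2K)R. \tag{6}$$

**Step 3: most minus triples have label $j$.** Consider the minus triples whose B-item lies in the short section. At most $N-2DR\le R$ B-items lie outside that section. By (4), there are at least $DR-K-R\ge(D-2)R$ such triples.

By (3), the second leg of each of them goes backward over a length of at least $2$. So it crosses at least one short edge, and at least two if its label equals its side.

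By (6), at most $(D+2K)R-(D-2)R=(2K+2)R$ of them have label $i$ and side $i$. At most $Y_j\le2KR$ of them have side $j$. Thus at least $(D-4K-4)R$ of them have label $j$.

Combining Steps 2 and 3, the number of triples with label $j$ is at least
$$(2D-6K-4)R\ge30KR>\tfrac23(40K+1)R\ge\tfrac23N. \qquad ∎$$

## 4. Proof of Theorem 1

Give each item a *weight* $w$:

| Item | A | B, side 1 | C, side 1 | B, side 2 | C, side 2 |
|---|---|---|---|---|---|
| Weight | 12 | 16 | 19 | 17 | 18 |

A set of items has weight exactly $47$ if and only if it is a triple. Indeed, two items weigh at most $38$ and four weigh at least $48$. Three items weigh at least $48$ if none is an A-item, and at most $43$ if two or more are. With exactly one A-item, the other two must weigh $16+19$ or $17+18$.

Put $K=96\delta$. If $\varepsilon$ is small enough and $n$ is large, then $N_0\le n/2$. So Proposition 5 applies with $N=n+\delta$ and with $N=n-\delta$. In either case, fix an integer $H$ with
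$$H>4\sum_{\text{items }o}|u_t(o)|\qquad(t=1,2).$$
Take $\lceil n/2\rceil$ agents of type 1 and $\lfloor n/2\rfloor$ agents of type 2. For large $n$, each type has at most $2N/3$ agents.

**Goods.** Let $N=n+\delta$, and give type $t$ the positive additive valuation $Hw+u_t$. By Proposition 5(1), every agent's 1-out-of-$N$ share is at least $47H$.

Suppose that $n-\delta=N-2\delta$ agents receive at least their shares. By the choice of $H$, each of their bundles has weight at least $47$. The total weight is $47N$, so at most $94\delta$ of these bundles weigh more than $47$.

At least $N-96\delta$ of the bundles are therefore triples. Each is feasible for its owner's type, since its value is at least $47H$. By Proposition 5(2), more than $2N/3$ of the owners have the same type. This is a contradiction.

**Chores.** Let $N=n-\delta$, and give type $t$ the positive additive cost $Hw-u_t$. Every agent's 1-out-of-$N$ share is at most $47H$.

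In a 1-out-of-$N$ MMS allocation, every bundle would have weight at most $47$. The deficits from $47$ sum to $47n-47N=47\delta$. So at least $n-47\delta=N-46\delta$ bundles would be triples, each feasible for its owner's type. This again contradicts Proposition 5(2). ∎

## 5. Proof of Theorem 3

Fix an integer $\delta\ge1$. Use the path $P$ of Section 2, without short edges, with $k=46\delta$ and $h=2k+2$.

Take every mark with multiplicity $1/2$. This fractional multiset has $f\le p$ and $s\ge0$ everywhere, and $s=k+1$ on every leaf edge.

For each edge $xy$, add the trips $(x,y,y)$ and $(y,y,x)$, each with multiplicity $0$ or $1/2$, so as to round $f$ up and $s$ down to integers. The three properties above still hold. By (2), $\alpha-\beta$ and $\beta-\gamma$ are now integral. Add idle trips with multiplicity $0$ or $1/2$ to make $\beta$ integral, which also makes $\alpha$ and $\gamma$ integral. The total multiplicity is at most $3E$, and further idle trips bring it to any prescribed integer $N\ge3E$.

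At each vertex $x$, create $\alpha(x)$ A-items, $\beta(x)$ B-items and $\gamma(x)$ C-items. Give them scores $u=-F(x)$, $F(x)+L(x)$, $-L(x)$ and weights $w=12,16,19$, respectively. With $H>4\sum_o|u(o)|$, give each item the size
$$\frac{Hw-u}{47H}\in\left(\tfrac14,\tfrac12\right).$$

A triple fits in a unit bin exactly when its trip is feasible. Splitting each trip's multiplicity evenly among identical items gives a fractional cover of total weight $N$. Thus $\mathrm{LP}\le N$.

Suppose the items fit in $N+\delta$ bins. As in the proof for chores, at least $N-46\delta=N-k$ bins hold feasible triples. By (2), these triples have $f\le p+k$ and $s\ge-k$ everywhere, and $s\ge1$ on every leaf edge. This contradicts Lemma 4.

Hence $\mathrm{OPT}>N+\delta$ whenever $N\ge3E=2^{O(\delta^2\log(2\delta))}$, which proves the theorem. ∎

## 6. Proof of Theorem 2

The notation in this section is independent of the previous sections. Let $n$ be large, and put
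$$T=\lceil4\log_2n\rceil+8,\qquad d=n-4T-\lceil4T\ln(1+n^3)\rceil-1.$$
Let $\mu_i$ be agent $i$'s 1-out-of-$d$ share. By adding chores of cost zero, assume that there are $m>n^2$ chores. Write agent $i$'s costs in sorted order as $c_i(1)\ge\dots\ge c_i(m)$, and call the indices *ranks*.

A *request* of agent $i$ is a vector $x\in\mathbb R_{\ge0}^m$ with $\sum_kc_i(k)x_k\le\mu_i$. Its *load* at rank $k$ is $X(k)=x_1+\dots+x_k$.

It suffices to find one integral request for each agent such that the total load at every rank $k$ is at least $k$. To see this, list all requested ranks with multiplicity in nondecreasing order. The $k$th entry is at most $k$. For $k=m,\dots,1$, let the agent $i$ who requested the $k$th entry take her cheapest remaining chore. Since $k$ chores remain, it costs her at most $c_i(k)$, and hence at most the cost of that entry.

**Lemma 6.** Let $\lambda:[n^2]\to(0,\infty)$ be nonincreasing, and write $\lambda(B)=\sum_{k\in B}\lambda(k)$. Suppose that each of at most $n$ agents has a finitely supported distribution on pairs $(B,\rho)$, with $B\subseteq[n^2]$, $\lambda(B)\le1$ and $\rho\ge0$. Put $G(k)=\sum_i\mathbb E|B_i\cap[k]|$. Then each agent can choose a pair from her support so that
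$$\sum_i\rho_i\ge\sum_i\mathbb E\rho_i,\qquad \sum_i|B_i\cap[k]|\ge G(k)-\frac{T}{\lambda(k)}\quad\text{for all }k\le n^2.$$

*Proof.* Call an agent *undecided* if her support has more than one element. Suppose there are $r\ge8$ undecided agents. The *mass* of rank $k$ is $\lambda(k)$ times the expected number of undecided agents whose set contains $k$. The total mass is at most $r$.

Scan the ranks in increasing order, closing an interval as soon as its mass exceeds $4$. This gives at most $r/4+1$ intervals.

Consider all choices of distributions for the undecided agents, within their current supports, that preserve $\sum_i\mathbb E\rho_i$ and the total expected number of elements in each interval. They form a nonempty polytope defined by nonnegativity and at most $r+r/4+2$ equations. Move to a vertex. It has at most that many positive coordinates, so at most $r/4+2\le r/2$ agents remain undecided.

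This step preserves $G$ at the ends of the intervals. For any other rank $k$, the part of its interval up to $k$ had mass at most $4$. That part contributed at most $4/\lambda(k)$ through the undecided agents, so $G(k)$ falls by at most $4/\lambda(k)$.

After at most $\log_2n$ steps, fewer than $8$ agents are undecided. Each of them chooses a pair with the largest $\rho$ in her support. Each such choice lowers $G(k)$ by at most $1/\lambda(k)$. ∎

Set aside $4T$ agents, each of whom requests one copy of rank 1. This is a valid request, because $c_i(1)\le\mu_i$. Let $I$ be the set of remaining agents. We choose $\lambda$ by a fixed-point argument, so that a few agents in $I$ pay for the rounding loss in Lemma 6.

**Choosing $\lambda$.** For $i\in I$, let $\mathcal B_i$ be the family of subsets of $[n^2]$ that cost her at most $\mu_i$. Consider the nonnegative vectors $y=(y_{iB})_{i\in I,B\in\mathcal B_i}$ with $\theta_i:=\sum_By_{iB}\le1$ for all $i$. For such $y$, define
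$$S(k)=4T+\sum_{i,B}y_{iB}|B\cap[k]|,\qquad \lambda(k)=\frac{T}{S(k)}\le\frac14 .$$
Let $\psi:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $[1/2,3/4]$, and equal to $0$ outside $(1/4,1)$. By Brouwer's theorem, there is a $y$ with
$$y_{iB}=\frac{\psi(\lambda(B))}{\max\{1,\ \sum_{B'\in\mathcal B_i}\psi(\lambda(B'))\}}\qquad\text{for all }i,B.$$

This $y$ has two properties.

- If $y_{iB}>0$, then $1/4<\lambda(B)<1$.
- If some $B\in\mathcal B_i$ has $\lambda(B)>1$, then $\theta_i=1$. Indeed, deleting ranks from $B$ one at a time produces a set $B'\in\mathcal B_i$ with $\lambda(B')\in[1/2,3/4]$.

The first property gives
$$\frac14\sum_i\theta_i\le\sum_{i,B}y_{iB}\lambda(B)=T\sum_{k\le n^2}\frac{S(k)-S(k-1)}{S(k)}\le T\ln\frac{S(n^2)}{S(0)}\le T\ln(1+n^3).$$
By the choice of $d$,
$$\eta:=\frac1d\sum_{i\in I}(1-\theta_i)\ge\frac{d+1}{d}\ge1+\frac1n.$$

**Choosing the requests.** Interpret a pair $(B,\rho)$ as the vector that equals the indicator of $B$ on $[n^2]$ and equals $\rho$ on every later rank.

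For each agent $i\in I$, fix a partition of the ranks into $d$ bundles, each of cost at most $\mu_i$. Represent each bundle $J$ by the pair
$$\left(J\cap[n^2],\ \frac{c_i(J\setminus[n^2])}{c_i([m]\setminus[n^2])}\right),$$
using $\rho=1/d$ if the denominator is zero. These $d$ pairs are requests, and their average has every coordinate equal to $1/d$.

Let agent $i$ choose $(B,0)$ with probability $y_{iB}$. With the remaining probability $1-\theta_i$, she chooses one of her $d$ bundle requests uniformly at random. By the two properties of $y$, every pair in her support has $\lambda(B)\le1$. Moreover,
$$G(k)=S(k)-4T+\eta k,\qquad \sum_i\mathbb E\rho_i=\eta.$$

Apply Lemma 6. The loss at rank $k$ is at most $T/\lambda(k)=S(k)$. Including the $4T$ agents set aside, the total load is at least $\eta k$ for all $k\le n^2$. Since $\sum_i\rho_i\ge\eta$, the same bound holds for $k>n^2$, where $\eta k>k+n$.

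Finally, replace each load function $X$ by $\lfloor X\rfloor$. The result is an integral request, because the cost of a request equals $\sum_k(c_i(k)-c_i(k+1))X(k)$, with $c_i(m+1)=0$. The total load is unchanged for $k\le n^2$ and falls by less than $n$ for $k>n^2$. It is therefore at least $k$ at every rank $k$, as required. ∎

## 7. What remains open

We now have $\Delta^\pm(n)=(\log n)^{\Theta(1)}$, but the exponent is only known to lie between $1/2$ and $2$. For the bin packing gap it lies between $1/2$ and $1$. Our instances are very large, and we do not determine the smallest $n$ for which a 1-out-of-$(n+1)$ MMS allocation can fail to exist.
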